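\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\eu}[2]{\langle #1,#2\rangle}
\newcommand{\pt}[1]{\par\bigskip\noindent{\bf (#1)}\quad}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1:}\ }
\newcommand{\eop}{\hfill$\Box$\par}

\begin{document}
\title{Rigidity of quiver moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a moduli space of semistable representations of a quiver. We show that the universal bundles have no higher extensions, whatever the stability parameter is. This proves Schofield's partial tilting conjecture.

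Moreover, we show that all infinitesimal deformations of $M$ are detected at its nodes in codimension three, provided that the quiver has no oriented cycles. If there are no such nodes, then $M$ is rigid.
\end{abstract}

\tableofcontents

\section{Introduction}

\pt{1.1}
A variety is called rigid if all its first order deformations are trivial. A moduli space of quiver representations is built from discrete data, so one expects it to be rigid. This is not always true. The Segre cubic is such a space, and it deforms to a smooth cubic threefold. We will see that nodes like those of the Segre cubic are the only source of deformations, however complicated the other singularities may be.

\pt{1.2}
For smooth moduli spaces, rigidity is closely tied to a conjecture of Schofield, which predicts that the universal bundle is partial tilting, i.e.\ has no higher self-extensions. The toric case was studied by Altmann and Hille \cite{AH}. Belmans, Brecan, Franzen, Petrella and Reineke \cite{BBFPR} proved both the vanishing and the rigidity under two assumptions. The dimension vector $\alpha$ has to be coprime to the stability parameter, so that the space is smooth. It also has to be ``strongly amply stable'', which is a numerical condition on every destabilizing $e<\alpha$.

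Deformations of singular quiver varieties were investigated in the toric case by Altmann and van Straten \cite{AS}. The singularities of small dimension were listed in \cite{BLW}.

\pt{1.3}
Here we drop both assumptions. All we ask is that a stable representation exists. The results, stated precisely in \S 2, are the following.
\begin{itemize}
\item Schofield's vanishing holds for every quiver, every dimension vector and every stability parameter.
\item A germ of a quiver moduli space $M$ is rigid if and only if it is smooth in codimension three.
\item If the quiver has no oriented cycles, the tangent sheaf of $M$ has no higher cohomology. So $M$ is rigid as soon as it is smooth in codimension three. In particular, this covers all smooth $M$.
\end{itemize}

In \S 3 we delete divisors from the space of representations without changing its quotient. On the remaining affine variety, the inequality needed for Teleman's quantization theorem always holds. In \S 4 and \S 5 we study the local models and prove that their basic modules of covariants are Cohen--Macaulay. In \S 6 this yields a two-term resolution of the tangent sheaf, apart from one five-dimensional case which is treated by hand.

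Six points on a line serve as a running example. Applications to other classical spaces are collected in \S 7. We do not discuss obstructions in the non-rigid cases.

\pt{1.4}
The use of Teleman's theorem for quiver moduli is due to \cite{BBFPR}. Deleting divisors is a geometric form of Schofield's perpendicular calculus, and it is related to Bocklandt's reduction steps \cite{Bo}. Comparing invariant vector fields with vector fields on the quotient by a depth argument follows Schwarz \cite{Schw}. The passage from depth to rigidity is Schlessinger's \cite{Schl}.

\section{Quiver moduli and their deformations}

\pt{2.1}
We work over $\C$. Let $Q$ be a finite quiver with arrows $a:s(a)\to t(a)$. Its Euler form is
\[
\eu de=\sum_i d_ie_i-\sum_a d_{s(a)}e_{t(a)} .
\]
It equals $\dim\Hom(V,W)-\dim\Ext^1(V,W)$ for representations $V,W$ of dimension vectors $d,e$.

Fix a dimension vector $\alpha$ and an integral linear form $\theta$ with $\theta(\alpha)=0$. The group $G=(\prod_i GL_{\alpha_i})/\C^*$ acts on
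\[
R=\bigoplus_a\Hom(\C^{\alpha_{s(a)}},\C^{\alpha_{t(a)}}) .
\]
A representation is semistable (stable) if $\theta\le 0$ ($\theta<0$) on all its proper non-zero subrepresentations. By \cite{Ki}, these are the notions of geometric invariant theory for a linearization $\cL=\cL_\theta$ of the trivial line bundle, and every linearization arises from some $\theta$. We obtain a good quotient
\[
\pi:R^{ss}\longrightarrow M ,
\]
where $M$ is normal, Cohen--Macaulay, and projective over $R/\!/G$. If $Q$ has no oriented cycles, $M$ is projective.

{\em We always assume that the stable locus $R^s$ is not empty.} Then $R^s\to M^s$ is a principal $G$-bundle, and $\dim M=1-\eu\alpha\alpha$.

\hd{Example}
Take six sources of dimension one, each joined to a sink of dimension two. Then $M$ parametrizes points $p_1,\dots,p_6\in\PP^1$, and $\theta$ amounts to a choice of weights for them. Equal weights give the Segre cubic with its ten nodes. The weights $(4,1,1,1,1,1)$ give $\PP^3$.

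\pt{2.2}
Denote by $\cH_{ij}$ the $G$-equivariant bundle $\Hom(\C^{\alpha_i},\C^{\alpha_j})\otimes\cO_R$, and put $\cE_{ij}=(\pi_*\cH_{ij})^G$. If $M$ is a fine moduli space with universal bundles $\mathcal U_i$, then $\cE_{ij}=\mathcal U_i^\vee\otimes\mathcal U_j$.

\hd{Theorem}
{\em $H^p(M,\cE_{ij})=0$ for all vertices $i,j$ and all $p>0$.}

\hd{Proof} cf.\ (3.4).

\pt{2.3}
Let $\Theta_M$ be the tangent sheaf. First order deformations of $M$ are classified by $T^1_M=\Ext^1(\Omega_M,\cO_M)$, and those of its germs by the sheaf $\cT^1=\mathcal Ext^1(\Omega_M,\cO_M)$. Let $\Sigma$ be the reduced union of the components of $\operatorname{Sing}M$ which have codimension three in $M$.

\hd{Theorem}
{\em\begin{itemize}
\item[(1)] $M$ is smooth in codimension two. At a general point of $\Sigma$ it is, \'etale locally, the product of the node $xy=zw$ with a smooth space.
\item[(2)] If $\Sigma\ne\emptyset$, then $\alpha=e+e'$ for dimension vectors $e,e'$ with $\theta(e)=0$ and $\eu e{e'}=\eu{e'}e=-2$.
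\item[(3)] $\cT^1$ is a torsion free $\cO_\Sigma$-module of rank one. In particular, the germ $(M,x)$ is rigid if and only if $x\notin\Sigma$.
\end{itemize}}

\hd{Proof} cf.\ (6.5). Part (1) also follows from \cite{BLW}.

\pt{2.4}
{\bf Theorem:}
{\em Assume that $Q$ has no oriented cycles. Then $H^p(M,\Theta_M)=0$ for all $p>0$, and
\[
T^1_M=H^0(\Sigma,\cT^1).
\]
In particular, $M$ is rigid if it is smooth in codimension three.}

\hd{Proof} cf.\ (6.6) and (6.7).

\hd{Example}
For six points on a line, $\dim T^1_M$ is the number of nodes. For the Segre cubic we recover the ten moduli of cubic threefolds.

\section{Deleting divisors}

\pt{3.1}
For $0\le e\le\alpha$, let $Z_e\subseteq R$ be the set of representations having a subrepresentation of dimension $e$. We recall a dimension count from \cite{Scho}.

\hd{Lemma}
{\em $Z_e$ is closed and irreducible. If there are representations $W,W'$ of dimensions $e$ and $\alpha-e$ with $\Hom(W,W')=0$, then $\codim Z_e=-\eu e{\alpha-e}$.}

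\hd{Proof}
The pairs consisting of a representation and a subrepresentation of dimension $e$ form a vector bundle over a product of Grassmannians. This variety has dimension $\dim R+\eu e{\alpha-e}$ and maps properly onto $Z_e$. At the pair $W\subseteq W\oplus W'$, the tangent space of the fiber is $\Hom(W,W')=0$. Hence the map is generically finite.\eop

\pt{3.2}
Let $\mathcal D$ be a finite set of $G$-invariant prime divisors of $R$, and let $Y\subseteq R$ be their complement. It is an affine $G$-variety, so it has a semistable locus $Y^{ss}$ of its own with respect to $\cL$.

\hd{Definition}
{\em $Y$ is called admissible if
\begin{itemize}
\item[(i)] $\mathcal D$ contains all prime divisors lying in $R\setminus R^{ss}$, and
\item[(ii)] each prime divisor of $M$ is dominated by a prime divisor of $R^{ss}$ which meets $Y$.
\end{itemize}}

Every prime divisor of $M$ is dominated by some prime divisor of $R^{ss}$, since it is generically Cartier and $\pi$ is surjective. So deleting just the divisors in (i) gives an admissible $Y$.

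\hd{Lemma}
{\em If $Y$ is admissible, then $Y^{ss}=Y\cap R^{ss}$, and $\pi:Y^{ss}\to M$ is a good quotient.}

\hd{Proof}
Choose $k>0$ such that $\cL^k$ descends to a line bundle $L$ on $M$ and such that $H^0(R,\cL^{km})^G=H^0(M,L^m)$ for all $m\ge1$. Let $g\in H^0(Y,\cL^{km})^G$. Since $\C(R)^G=\C(M)$, it is the pull-back of a rational section of $L^m$. By (ii), this section has no pole along any prime divisor. As $M$ is normal, it is regular.

Thus $Y$ and $R$ have the same invariant sections of $\cL^{km}$ for $m\geq1$. These sections determine both the semistable locus and the quotient.\eop

\pt{3.3}
We recall the quantization theorem (\cite{Te}; see \cite{HL}, \S 2.1 and Theorem 3.29). Let $Y$ be a smooth affine $G$-variety, and fix an invariant norm on one-parameter subgroups. Then $Y\setminus Y^{ss}$ is a disjoint union of smooth Kempf--Ness strata
\[
S_\lambda\cong G\times_{P_\lambda}Y_\lambda .
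\]
Here $Y_\lambda$ is the set attracted by $\lambda$ to an open subset $C_\lambda$ of its fixed locus, and $\lambda$ is a most destabilizing one-parameter subgroup for each point of $C_\lambda$. Let $\eta_\lambda$ be the absolute value of the $\lambda$-weight of the determinant of the normal bundle of $S_\lambda$ along $C_\lambda$.

{\em Let $\cH$ be an equivariant vector bundle whose $\lambda$-weights along each $C_\lambda$ have absolute value less than $\eta_\lambda$. Then
\[
H^p(Y^{ss},\cH\otimes\cL^m)^G=H^p(Y,\cH\otimes\cL^m)^G\qquad\text{for all }p\text{ and all }m\ge0 .
\]}
(The theorem needs the bound on one side only, and the twist by $\cL^m$ moves the weights away from that side.)

\pt{3.4}
{\bf Proposition:}
{\em If $Y$ is admissible, then $H^p(Y^{ss},\cH_{ij}\otimes\cL^m)^G=0$ for $p>0$ and $m\ge0$.}

(Deleting only the unstable divisors leaves $Y^{ss}=R^{ss}$, so this implies Theorem (2.2).)

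\hd{Proof}
Since $Y$ is affine, it suffices to check the inequality of (3.3). A point $V\in C_\lambda$ is a direct sum of representations $V_1\oplus\dots\oplus V_n$, $n\ge2$, on which $\lambda$ has weights $k_1>\dots>k_n$. These are defined up to a common constant. The weights of $\cH_{ij}$ are bounded in absolute value by $k_1-k_n$.

The stratum is isomorphic to $G\times_{P_\lambda}Y_\lambda$, so the infinitesimal action $\mathfrak g\to R$ at $V$ is injective on the part of negative weight, and the cokernel on this part is the normal space. This says that $\Hom(V_u,V_v)=0$ for $u<v$, and that the normal space is $\bigoplus_{u<v}\Ext^1(V_u,V_v)$. Let $e_r$ be the dimension vector of $V_1\oplus\dots\oplus V_r$. By Lemma (3.1),
\[
\eta_\lambda=\sum_{u<v}(k_u-k_v)\dim\Ext^1(V_u,V_v)=\sum_{r=1}^{n-1}(k_r-k_{r+1})\,\codim Z_{e_r}.
\]

Write $|V_u|$ for the total dimension. We normalize by $\sum_u|V_u|k_u=0$ and use the norm $\|\lambda\|^2=\sum_u|V_u|k_u^2$. Every choice of weights on the $V_u$ fixes $V$, and among these choices $\lambda$ maximizes $\sum_uk_u\theta(V_u)/\|\lambda\|$. By the Cauchy--Schwarz inequality, $k_u=c\,\theta(V_u)/|V_u|$ with $c>0$. The slopes $\theta(V_u)/|V_u|$ therefore decrease, and $\theta(e_r)>0$.

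Hence $Z_{e_r}$ lies in $R\setminus R^{ss}$. It contains the point $V\in Y$, so by (3.2)(i) it is not a divisor. We obtain $\codim Z_{e_r}\ge2$ and $\eta_\lambda\ge2(k_1-k_n)$.\eop

\hd{Example}
For the weights $(4,1,1,1,1,1)$, the five loci $p_1=p_j$ are unstable sets $Z_e$ of codimension one. So the estimate breaks down on $R$, but it holds on their complement.

\section{Local settings}

\pt{4.1}
Let $Y$ be admissible, let $x\in M$, and let $V\in Y^{ss}$ lie in the closed orbit over $x$. Its stabilizer $G_x$ is reductive, so $\operatorname{End}(V)$ is semisimple. This means that
\[
V=\bigoplus_vB_v^{\oplus\beta_v}\qquad\text{with}\qquad\dim\Hom(B_v,B_w)=\delta_{vw}.
\]
(The $B_v$ are semistable with $\theta(B_v)=0$. They need not be stable.) Let $Q_x$ be the quiver with $\dim\Ext^1(B_v,B_w)$ arrows from $v$ to $w$. The map $\iota(b)=\sum_vb_v\,\underline{\dim}\,B_v$ respects the Euler forms.

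The normal space to the orbit is $R_x=\Ext^1(V,V)$, which is the space of representations of $Q_x$ of dimension $\beta$. By Luna's slice theorem \cite{Lu}, the maps
\[
Y^{ss}\to M\qquad\text{and}\qquad G\times_{G_x}R_x\to R_x/\!/G_x
\]
become isomorphic over a common \'etale neighborhood of $x$ and $0$; cf.\ \cite{LP}. In particular, a general point of $R_x$ has a closed orbit and trivial stabilizer, i.e.\ it is a simple representation.

We call $x$ {\em free} if $G_x$ is trivial. The free points form a smooth open set, over which $\pi$ is a principal bundle.

\pt{4.2}
{\bf Definition:}
{\em A setting is a quiver together with a dimension vector $\beta$ of a simple representation, such that all $\beta_v\geq 1$ and $|\beta|=\sum_v\beta_v\ge2$. It is called ample if the non-simple representations have codimension at least two. It is called balanced if the group acts trivially on the determinant of the space of representations.}

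\medskip
Thus each non-free point has a setting $(Q_x,\beta)$. The quiver of a setting is strongly connected. Denote by $\ell_v$ the number of loops at $v$, and by $p_v$ the sum of the $\beta_{s(a)}$ over the other arrows ending in $v$. With $\epsilon_v$ the unit vector at $v$, put
\[
d_v:=-\eu\beta{\epsilon_v}=p_v+(\ell_v-1)\beta_v .
\]

\hd{Remark}
We have $d_v\ge0$, because the arrows ending in $v$ are jointly surjective in a simple representation. If $d_v=0$, then $\ell_v=0$, since otherwise the quiver would be a single loop and $|\beta|=1$. In this case the incoming arrows form a square matrix. Its determinant defines a divisor of representations which have the simple representation of dimension $\epsilon_v$ as a quotient. In particular, $d_v\ge1$ in an ample setting.

\pt{4.3}
The quotient of a setting has dimension $1+\sum_v\beta_vd_v$. The subspace fixed by the whole group has dimension $\sum_v\ell_v$. We denote the difference by
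\[
\tau=1+\sum_vt_v,\qquad t_v:=\beta_vd_v-\ell_v .
\]
If $x$ is a general point of a component of the non-free locus, then this component has codimension $\tau$ in $M$.

\hd{Lemma}
{\em\begin{itemize}
\item[(1)] If $\tau=1$, then all $\beta_v=1$, and the arrows which are not loops form one oriented cycle.
\item[(2)] In an ample setting, $\tau\ge3$. If equality holds, then $\beta=(1,1)$, and there are two arrows in each direction between the two vertices.
\end{itemize}}

\hd{Proof}
Suppose there is only one vertex. Then $\ell,\beta\ge2$ and $\tau=(\ell-1)(\beta^2-1)\ge3$. Equality holds only for pairs of $2\times2$ matrices. This setting is not ample, since the non-simple pairs form the divisor $\det[A,B]=0$.

Now let there be several vertices. Then all $p_v\ge1$, and
\[
t_v=\begin{cases}\beta_v(p_v-\beta_v)&\text{if }\ell_v=0,\\ \beta_vp_v-1+(\ell_v-1)(\beta_v^2-1)&\text{if }\ell_v\ge1.\end{cases}
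\]
So $t_v\ge0$. Equality means that $p_v=\beta_v$, and that $\ell_v=0$ or $\beta_v=1$.

(1) If all $t_v$ vanish, then $\beta$ does not decrease along any arrow. Hence it is constant, and apart from loops exactly one arrow ends in each vertex. These arrows form an oriented cycle. If the constant were larger than one, there would be no loops and hence no simple representation.

(2) If $t_v=0$, the incoming arrows other than loops form a square matrix, and its determinant defines a divisor of non-simple representations. So all $t_v\ge1$, and $\tau\ge3$.

If $\tau=3$, there are two vertices, both with $t_v=1$. For $\beta_v\ge2$ this forces $(\beta_v,p_v,\ell_v)=(2,1,1)$. Then the loop $A$ and the incoming vector $u$ give the non-simple divisor $\det(u,Au)=0$, which is excluded. Hence $\beta_v=1$ and $p_v=2$ at both vertices.\eop

\hd{Example}
At a node of the Segre cubic, the six points form two triple points. The two summands have Euler pairing $-2$ in both directions, so we get the setting of (2), without loops.

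\pt{4.4}
{\bf Lemma:}
{\em In an ample, balanced setting, $N(b):=-\eu b{\beta-b}\ge2$ for all $0<b<\beta$.}

\hd{Proof}
Let $I$ be the set of vertices with $0<b_v<\beta_v$. Assume first that each vertex of $I$ carries a loop. Take representations $W,W'$ of dimensions $b$ and $\beta-b$ on which all loops act by $0$ and by $1$, respectively. Then $\Hom(W,W')=0$, and (3.1) gives $N(b)=\codim Z_b\ge2$.

Now let $v_0\in I$ have no loop. We use a variant of an identity of Kac \cite{Ka}. Put $x_v=b_v/\beta_v$ and $w_a=\beta_{s(a)}\beta_{t(a)}$. Being balanced means that
\[
\sum_{s(a)=v}w_a=\sum_{t(a)=v}w_a=\beta_v(\beta_v+d_v)\qquad\text{for all }v .
\]
We insert $x(1-y)=\frac12(x-y)^2+x-\frac12x^2-\frac12y^2$ into
\[
N(b)=\sum_aw_ax_{s(a)}(1-x_{t(a)})-\sum_v\beta_v^2x_v(1-x_v)
\]
and obtain
\[
N(b)=\sum_{v\in I}d_v\,\frac{b_v(\beta_v-b_v)}{\beta_v}+\frac12\sum_aw_a\,(x_{s(a)}-x_{t(a)})^2 .
\]
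Each term of the first sum is at least $\frac12$. Since $N(b)$ is an integer, it is enough to show $N(b)>1$.
\begin{itemize}
\item For $|I|\ge3$ this is clear.
\item For $|I|=2$, the equation $N(b)=1$ would force $\beta_v=2$ and $d_v=1$ on $I$, and $x$ would be constant. Then $\beta=2b$ and $d_v$ is even, a contradiction.
\item For $I=\{v_0\}$, each arrow at $v_0$ has $|x_{s(a)}-x_{t(a)}|\ge1/\beta_{v_0}$. So the second sum contributes at least $(\beta_{v_0}+d_{v_0})/\beta_{v_0}>1$.\eop
\end{itemize}

\section{The Cohen--Macaulay property}

\pt{5.1}
In this section, $R$ and $G$ belong to a setting. We put $X=R/\!/G$ and
\[
E_{vw}=\bigl(\Hom(\C^{\beta_v},\C^{\beta_w})\otimes\C[R]\bigr)^G .
\]

\hd{Proposition}
{\em In an ample setting, the $E_{vw}$ are maximal Cohen--Macaulay modules on $X$.}

\medskip
We prove this in (5.2) and (5.3).

\hd{Remark}
In the situation of (4.1), the $G_x$-module $\Hom(\C^{\alpha_i},\C^{\alpha_j})$ is a sum of modules $\Hom(\C^{\beta_v},\C^{\beta_w})$. So the invariant direct image of $\cH_{ij}$ from $Y^{ss}$ is, \'etale locally at $x$, a sum of modules $E_{vw}$ for the setting of $x$.

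\pt{5.2}
We start with the balanced case. Here we use the following consequence of Van den Bergh's criterion (\cite{VdB}; see also \cite{SV}, \S 4.4).

{\em Let a connected reductive group $G$ act on a vector space $R$ with trivial determinant, such that the general orbit is closed with finite stabilizer. For a real cocharacter $\lambda$ of a maximal torus, let $\eta(\lambda)$ be the sum of the positive $\lambda$-weights of $R$ minus the corresponding sum for $\mathfrak g$. Let $U$ be a representation whose $\lambda$-weights have absolute value less than $\eta(\lambda)$ for every $\lambda\ne0$. Then $(U\otimes\C[R])^G$ is maximal Cohen--Macaulay.}

(The hypothesis puts $\chi+2\rho$, for each highest weight $\chi$ of $U$ or $U^*$, into the interior of the zonotope spanned by the weights of $R$. So $\chi$ is strongly critical in the sense of loc.\ cit.)

In our case, $\lambda$ is a grading of $\bigoplus_v\C^{\beta_v}$ with weights $k_1>\dots>k_n$. Let $b_r$ be the dimension vector of the part of weight at least $k_r$. Since the sums of the positive and of the negative weights cancel, Lemma (4.4) gives
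\[
\eta(\lambda)=\sum_r(k_r-k_{r+1})N(b_r)\ge2(k_1-k_n).
\]
The weights of $\Hom(\C^{\beta_v},\C^{\beta_w})$ are bounded by $k_1-k_n$, so the criterion applies.

\pt{5.3}
For an arbitrary ample setting we pass to another model. Choose $\theta$ such that $\cL_\theta$ is the canonical bundle $\omega_R$ with its natural linearization. Let $\pi:R^{ss}\to X'$ be the quotient. Simple representations are stable. So $X'\to X$ is projective and birational, and the non-stable locus has codimension at least two in $R$, hence also in $X'$.

It follows that the settings of the points of $X'$ are ample. Indeed, their non-simple loci are cones, so the codimension can be read off near the origin.

These settings are also balanced. The connected stabilizer $G_x$ of a semistable point acts trivially on the fiber of $\omega_R$. The tangent space $\mathfrak g/\mathfrak g_x$ of a closed orbit is a self-dual $G_x$-module. So $G_x$ acts trivially on $\det R_x$.

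By (5.2) and Remark (5.1), the sheaf $\cE'=(\pi_*\cH_{vw})^G$ is maximal Cohen--Macaulay on $X'$. Moreover,
\[
\mathcal Hom(\cE',\omega_{X'})=\bigl(\pi_*(\cH_{wv}\otimes\omega_R)\bigr)^G ,
\]
because both sides agree on the stable locus and are direct images from there.

Now we apply Proposition (3.4) to $Y=R$, twice. For $m=0$ it gives $R\Gamma(X',\cE')=E_{vw}$. For $m=1$, together with Grothendieck duality, it gives
\[
\Ext^p_X(E_{vw},\omega_X)=H^p\bigl(X',\mathcal Hom(\cE',\omega_{X'})\bigr)=0\qquad(p>0).
\]
Hence $E_{vw}$ is maximal Cohen--Macaulay.\eop

\section{The tangent sheaf}

\pt{6.1}
We return to the notation of \S 2 and delete as much as we can. For each prime divisor of $M$ lying in $M\setminus M^s$, we keep one prime divisor of $R$ dominating it. All other prime divisors in $R\setminus R^s$ are deleted. The resulting $Y$ is admissible, and it has the following property.
\begin{itemize}
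\item[$(*)$] {\em Each $G$-invariant prime divisor of $Y^{ss}$ dominates a prime divisor of $M$, and different ones have different images.}
\end{itemize}
From now on, $\pi$, free points and settings refer to this $Y$.

\hd{Example}
For the weights $(2,2,1,1,1,1)$, the divisor $p_1=p_2$ meets $R^{ss}$ and is contracted to a point. So it is deleted.

\pt{6.2}
{\bf Lemma:}
{\em Let $\Delta\subseteq M$ be a prime divisor of non-free points. Then $\alpha=2e$ with $\eu ee=-1$. The general closed orbit over $\Delta$ has two summands, both of dimension $e$, and $\Delta$ is the set of all classes of direct sums of two semistable representations of dimension $e$.}

\hd{Proof}
By Lemma (4.3)(1), over a dense open subset $\Delta^\circ$ the closed orbits have the form $B_1\oplus\dots\oplus B_m$ with $m\ge2$. The only extensions between different summands are the lines $\Ext^1(B_v,B_{v+1})$, with $v$ taken modulo $m$. If $z_v$ are coordinates on these lines, then $\pi^{-1}(\Delta^\circ)$ is locally given by $z_1\cdots z_m=0$.

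So each fiber over $\Delta^\circ$ has $m$ components. At the closed orbit, each component is tangent to all of these lines but one, say $\Ext^1(B_v,B_{v+1})$. We label the component with the dimension vector of $B_v$. This defines a locally constant function on the smooth locus of $\pi^{-1}(\Delta^\circ)$, and that locus is connected by $(*)$. Hence all $B_v$ have the same dimension vector $e$.

Now $\dim\Ext^1(B_v,B_w)=-\eu ee$ for all $v\ne w$. This forces $m=2$ and $\eu ee=-1$. Finally, the classes of direct sums form an irreducible subset of $M\setminus M^s$ containing $\Delta^\circ$. It is closed, since the direct sum morphism is finite, and so it equals $\Delta$.\eop

\medskip
Thus there is at most one such $\Delta$, and it can occur only for $\dim M=5$. We call this the {\em exceptional case}. Otherwise we put $\Delta=\emptyset$.

In $M\setminus\Delta$ the non-free points have codimension at least two, and by $(*)$ the same holds for their preimage. So {\em all settings of points of $M\setminus\Delta$ are ample.}

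\pt{6.3}
{\bf Lemma:}
{\em The setting of a point $x\in\Delta$ is one of the following:
\begin{itemize}
\item[(a)] $\beta=(1,1)$, with two loops at each vertex and one arrow in each direction;
\item[(b)] $\beta=(2)$, with two loops.
\end{itemize}}

\hd{Proof}
The general closed orbits over $\Delta$ near $x$ correspond to sums of two simple representations of $Q_x$. Their dimension vectors are mapped to $e$ by $\iota$, so both have self-pairing $-1$.

Suppose that $d_v=0$ for some $v$. Then Remark (4.2) gives a divisor of representations with a composition factor of self-pairing $\eu{\epsilon_v}{\epsilon_v}=1$. By $(*)$, a general point of this divisor lies over a general point of $\Delta$. This is a contradiction.

So each $d_v=-2\eu e{\iota(\epsilon_v)}$ is positive and even. Since $\sum_v\beta_vd_v=-\eu\alpha\alpha=4$, we get $|\beta|=2$. Hence all $B_v$ have dimension $e$, and the numbers of arrows follow from $\eu ee=-1$.\eop

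\medskip
In both cases the quotient is $\C^5$, so $M$ is smooth along $\Delta$. In case (a), $\Delta$ is smooth too. In case (b), it is the product of $\C^2$ with the quadric cone $z_{11}z_{22}=z_{12}^2$. Here $z_{ij}=\operatorname{tr}(A_iA_j)$, where $A_1,A_2$ are the traceless parts of the two matrices.

\pt{6.4}
On $M$ we consider the sheaves
\[
\cA=\bigl(\pi_*(\mathfrak g\otimes\cO_{Y^{ss}})\bigr)^G,\qquad\cB=(\pi_*\Theta_{Y^{ss}})^G .
\]
The bundle $\mathfrak g\otimes\cO$ is a direct summand of $\bigoplus_i\cH_{ii}$, and $\Theta_Y=\bigoplus_a\cH_{s(a)t(a)}$. So by (3.4), $\cA$ and $\cB$ have no higher cohomology. By (5.1) they are maximal Cohen--Macaulay outside $\Delta$.

Along $\Delta$ they are locally free. This is clear in case (a). In case (b), it holds because the matrix valued covariants of two $2\times2$ matrices $A,B$ form a free module with basis $1,A,B,AB$.

\hd{Proposition}
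{\em There is an exact sequence
\[
0\to\cA\to\cB\to\Theta_M(-\log\Delta)\to0 .
\]}

\hd{Proof}
The infinitesimal action and the descent of derivations give a complex $\cA\to\cB\to\Theta_M$. It is a short exact sequence over the free points. Since $\cA$ is torsion free, the first map is injective. The cokernel $\cF=\cB/\cA$ satisfies
\[
\operatorname{depth}\cF_\xi\ge\dim\cO_{M,\xi}-1
\]
at every scheme point $\xi$.

The sheaf $\cF$ can be computed on a slice. In case (a), let $z_1,z_2$ be the two arrows between the vertices, and put $z=z_1z_2$. The invariant vector fields in these two directions are generated by $z_1\partial_{z_1}$ and $z_2\partial_{z_2}$. Their difference generates $\cA$, and both map to $z\partial_z$. So $\cF=\Theta_M(-\log\Delta)$ at these points.

The remaining non-free points form a set of codimension at least three, by (4.3)(2) and (6.3). There $\cF$ has depth at least two. Hence $\cF$ is reflexive, and it agrees everywhere with the reflexive sheaf $\Theta_M(-\log\Delta)$.\eop

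\pt{6.5}
{\bf Proof of Theorem (2.3):}
Singular points are non-free and lie outside $\Delta$. By Lemma (4.3)(2), they have codimension at least three, and the setting at a general point of $\Sigma$ is $\beta=(1,1)$ with two arrows in each direction. Its quotient is the product of a node with an affine space. This gives (1). For (2), take for $e,e'$ the dimension vectors of the two summands.

For (3), we embed $M$ locally into $\C^n$, with normal sheaf $\mathcal N$. There is an exact sequence
\[
0\to\Theta_M\to\cO_M^n\to\mathcal N\to\cT^1\to0 .
\]
Let $\mathcal I$ be the image of the middle map, and let $\xi$ be a singular scheme point of codimension at least four. Both $\cO_M$ and the reflexive sheaf $\mathcal N$ have depth at least two at $\xi$. So the local cohomology groups at $\xi$ satisfy
\[
H^0_\xi(\cT^1)\cong H^1_\xi(\mathcal I)\subseteq H^2_\xi(\Theta_M).
\]
The last group vanishes, because $\xi\notin\Delta$ and $\Theta_M=\cF$ has depth at least three there.

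Hence the only associated points of $\cT^1$ are the generic points of $\Sigma$. At each of them $\cT^1$ has length one, as it has for the node. This proves (3).\eop

\pt{6.6}
{\bf Proof of Theorem (2.4):}
By (6.4), $\Theta_M(-\log\Delta)$ has no higher cohomology. Outside the exceptional case, this sheaf is $\Theta_M$. In the exceptional case, we show in (6.7) that
\[
\mathcal Q=\Theta_M/\Theta_M(-\log\Delta)
\]
has no higher cohomology either. The formula for $T^1_M$ then follows from the exact sequence
\[
H^1(M,\Theta_M)\to T^1_M\to H^0(M,\cT^1)\to H^2(M,\Theta_M).
\]

\pt{6.7}
Assume that we are in the exceptional case and that $Q$ has no oriented cycles. Let $S$ be the moduli space for $e$ and $\theta$.

\medskip
(i) {\em $S$ is a del Pezzo surface of degree at least five.} We use Theorem 3.3 of \cite{Scho}: all representations of dimension $c+c'$ have a subrepresentation of dimension $c$ if and only if $\Ext^1(W,W')=0$ for some $W,W'$ of dimensions $c,c'$.

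If no representation of dimension $e$ were stable, this would hold for some non-trivial splitting $e=c+c'$ with $\theta(c)\ge0$. Doubling $W$ and $W'$ would show that no representation of dimension $\alpha$ is stable.

So our results apply to $S$, which has dimension $1-\eu ee=2$. By (2.3) it is smooth. By the non-exceptional case of (2.4), $H^1(S,\Theta_S)=0$. Being unirational, $S$ is rational, and rigid rational surfaces are del Pezzo surfaces of degree at least five \cite{BC}.

\medskip
(ii) {\em $\Delta\cong\Sym^2S$.} The direct sum map $\Sym^2S\to\Delta$ is finite and birational, and $\Delta$ is normal by (6.3).

Thus the singular locus of $\Delta$ is the diagonal $S$. By the local equations in (6.3), its ideal $\mathcal J\subseteq\cO_\Delta$ is the Jacobian ideal. So $\mathcal Q=\mathcal J\cdot\cO_\Delta(\Delta)$.

\medskip
(iii) {\em $\cO_\Delta(\Delta)$ pulls back to $\omega_S^{-1}\boxtimes\omega_S^{-1}$ on $S\times S$.} The pull-back is symmetric and $S$ is rational, so it has the form $L\boxtimes L$. The conormal bundle of $S$ in $M$ is $\mathcal J/\mathcal J^2=\Sym^2\Omega_S$. The quadratic equation of $\Delta$ identifies $\cO(-\Delta)|_S$ with
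\[
\ker\bigl(\Sym^2\Sym^2\Omega_S\to\Sym^4\Omega_S\bigr)=\omega_S^2 .
\]
Since $\operatorname{Pic}S$ is torsion free, $L=\omega_S^{-1}$. The involution acts trivially over the diagonal, so it acts by exchanging the two factors.

\medskip
We have obtained an exact sequence
\[
0\to\mathcal Q\to\cO_\Delta(\Delta)\to\omega_S^{-2}\to0 .
\]
By Kodaira vanishing on $S\times S$ and on $S$, the last two terms have no higher cohomology. On global sections, the last map is the multiplication
\[
\Sym^2H^0(S,\omega_S^{-1})\to H^0(S,\omega_S^{-2}).
\]
It is surjective, because the anticanonical embedding of $S$ is projectively normal. Hence $H^p(M,\mathcal Q)=0$ for $p>0$, and Theorem (2.4) follows.\eop

\section{Further examples}

\pt{7.1}
{\em Points in projective space.} The quotients $(\PP^{r-1})^n/\!/PGL_r$ are the moduli spaces for $n$ sources of dimension one, joined to a sink of dimension $r$. In a splitting $\alpha=e+e'$, let $e$ have dimension $s$ at the sink and contain $m$ sources, and define $s',m'$ in the same way. Then
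\[
\eu e{e'}=-(m-s)\,s',\qquad\eu{e'}e=-(m'-s')\,s .
\]
If both equal $-2$, then $s,s'\in\{1,2\}$, and
\[
n=m+m'=\Bigl(s+\frac2s\Bigr)+\Bigl(s'+\frac2{s'}\Bigr)=6 .
\]
So, {\em for $n\ne6$ and any weights admitting stable configurations, $(\PP^{r-1})^n/\!/PGL_r$ is rigid.}

\pt{7.2}
{\em Kronecker moduli.} Take two vertices joined by any number of parallel arrows, and write $\alpha=k\gamma$ with $\gamma$ primitive. The condition $\theta(e)=0$ means $e=j\gamma$. So (2.3)(2) asks for
\[
j(k-j)\eu\gamma\gamma=-2 .
\]
This leaves $k=2$ with $\eu\gamma\gamma=-2$, and $k=3$ with $\eu\gamma\gamma=-1$. Hence {\em all Kronecker moduli spaces of dimension different from $9$ and $10$ are rigid}, whether they are smooth or not.

The exceptional case of (6.2) occurs for three arrows and $\alpha=(2,2)$. Here $M$ is the $\PP^5$ of plane conics, and $\Delta$ is the cubic of line pairs.

\pt{7.3}
{\em Matrix invariants.} For one vertex with $m\ge2$ loops, $M$ is the spectrum of the ring of invariants of $m$ matrices of size $n$ under simultaneous conjugation. The equation in (2.3)(2) becomes $(m-1)\,j\,(n-j)=2$. If it holds, a general sum of simple representations of dimensions $j$ and $n-j$ does give a node. Hence {\em this ring is rigid if and only if $(m,n)$ is neither $(3,2)$ nor $(2,3)$.}

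\pt{7.4}
{\em Vector bundles on curves.} Consider the moduli space of semistable bundles of rank $r$ and a given degree on a smooth projective curve of genus $g\ge2$. It is, \'etale locally, a quotient of a space of quiver representations (cf.\ \cite{La}). The Euler pairing of two summands of ranks $r_1,r_2$ is $(1-g)r_1r_2$.

By Theorem (2.3), {\em all singularities of this space are rigid unless $(g,r)$ is $(3,2)$ or $(2,3)$.} The two exceptions are the cases of Coble's quartic and of the double cover branched along the Coble sextic.

\end{document}
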